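# The order on two-sided cells and Adams operations

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group over $\mathbf C$ with Weyl group $W$. The special unipotent classes of $G$ correspond to the two-sided cells of $W$, and by [B09], [G12] the closure order corresponds to the order of [KL]. In [L21] Lusztig studies the covering relations of this order. He attaches a Coxeter number to each of them, and he conjectures that the local intersection cohomology is given by a corresponding set of exponents. The conjecture was proved in [JLS]. These results rest on lists of closure relations, compiled type by type.

The order on two-sided cells is defined for any finite Coxeter group and any weight function. For unequal weights it has been computed for dihedral groups and $F_4$ ([L03], [G04]). In type $B_n$ it is known only for special weights (see for example [GI06]), and conjectural descriptions are given in [Go], [G12], [GI13].

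In this paper we determine the order for all finite Coxeter groups and all weight functions. The answer is a single rule involving the character table, and its proof does not use the classification. The rule appears to be new even for equal weights. It also attaches a "Coxeter number" and "exponents" to each covering relation in a uniform way.

**0.2.** Let $(W,S)$ be a finite Coxeter group with longest element $w_0$. Let $V$ be its complexified reflection representation and let $r=\dim V$. We fix a weight function $L$ (see [L03]) such that $L(s)$ is a positive integer for $s\in S$. If a reflection $t$ is conjugate to $s\in S$, we set $L_t=L(s)$.

For $E\in\operatorname{Irr}(W)$ let $\chi_E$ be its character and $d_E$ its dimension. For $m\in\mathbf Z$ we define integers
$$\omega_E=\frac1{d_E}\sum_tL_t\,\chi_E(t),\qquad \nu_m(E,E')=\frac1{|W|}\sum_{w\in W}\chi_E(w)\chi_{E'}(w)\operatorname{tr}(w^m,V),$$
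where $t$ runs over the reflections. Thus $\nu_m(E,E')$ is the multiplicity of $E'$ in $E\otimes\psi^m(V)$, where $\psi^m$ is the Adams operation. We say that $E,E'$ are *linked* if $\nu_m(E,E')\ne0$ for some $m\ge1$.

Let $H$ be the Hecke algebra over $\mathbf Z[v,v^{-1}]$, with standard basis $T_w$ and relations $(T_s-v^{L(s)})(T_s+v^{-L(s)})=0$. Let $c_w$ be its Kazhdan–Lusztig basis [L03, 5.2]. The simple modules of $\mathbf R(v)\otimes H$ are denoted by $E_v$, for $E\in\operatorname{Irr}(W)$.

Each $E_v$ occurs in the subquotient of $H$ with basis $\{c_w;w\in\mathbf c\}$ for exactly one two-sided cell $\mathbf c=\mathbf c_E$. We write $E\le E'$ if $\mathbf c_{E'}\le_{LR}\mathbf c_E$. With this normalization the unit representation is the largest element.

For $I\subset\operatorname{Irr}(W)$ let $e_I$ be the corresponding central idempotent of $\mathbf R(v)\otimes H$. Following Rouquier [R99], we call $F$ a *family* if it is a minimal nonempty subset such that $e_F\in\mathbf Z((v^{-1}))\otimes H$. The families partition $\operatorname{Irr}(W)$. Their definition does not involve the basis $c_w$.

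**Theorem 0.3.** *We have $E\le E'$ if and only if there is a sequence $E=E_0,E_1,\dots,E_n=E'$ such that, for each $i$, one of the following holds:*

(i) *$E_{i-1},E_i$ are in the same family;*

(ii) *$E_{i-1},E_i$ are linked and $\omega_{E_{i-1}}<\omega_{E_i}$.*

*The equivalence classes for $\le$ are the families.*

**0.4.** For a Weyl group with equal weights, this expresses the closure order on special unipotent classes through the character table. In type $B_n$, for arbitrary weights, it says that the order is generated by moving one rim hook of a bipartition without decreasing $\omega$ (Corollary 5.2). It also shows that $\le$ is generated by the families together with the composition factors of standard modules for the rational Cherednik algebras with parameters $kL$, $k>0$ (see 2.4).

By 0.3, $\le$ is a partial order on the families. Two families are *adjacent* if one covers the other. Let $\theta$ be the ring automorphism of $H$ given by $v\mapsto-v$, $T_s\mapsto(-1)^{L(s)}T_s$. It induces a permutation $E\mapsto E^\theta$ of $\operatorname{Irr}(W)$. Since $\theta(c_w)=\pm c_w$, this permutation preserves each cell.

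**Theorem 0.5.** *Let $F<F'$ be adjacent families. Let $E\in F$, $E'\in F'$ and $h=\omega_{E'}-\omega_E$. Then for all $m$ we have*

(a) $\nu_m(E,E')\ge0$;

(b) $\nu_{m+h}(E,E')=\nu_m(E^\theta,E'^\theta)$.

Suppose that $\theta$ fixes $E$ and $E'$. For a Weyl group with equal weights this holds except for the representations of dimension $512$ in $E_7$ and $4096$ in $E_8$. Since $\nu_{-m}=\nu_m$, the numbers $\nu_1,\dots,\nu_{h-1}$ are then the multiplicities of a multiset in $[1,h-1]$ which is stable under $m\mapsto h-m$. We call it the set of *exponents* of $(E,E')$.

In the setting of [L21], $h$ is the larger of the Coxeter numbers attached there to an edge and to its dual edge. This follows from [L21, 0.3] and 1.1(b) below.

The proof also gives a formula for the $a$-invariant (defined in 1.1). We set $x_+=\max(x,0)$ and
$$\bar\nu(E,E')=\frac1{|W|}\sum_w\chi_E(w)\chi_{E'}(w)\dim V^w.$$

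**Theorem 0.6.** *For any $E\in\operatorname{Irr}(W)$ we have*
$$a_E=\frac1{d_E}\sum_{E'}(\omega_{E'}-\omega_E)_+\,\bar\nu(E,E')\,d_{E'}.$$

**0.7.** The proof counts the zeros of the discriminant of an ideal of $H$. The basis $c_w$ gives a lower bound for their number, and equality says that the ideal is spanned by constant combinations of the $c_w$ (§1). The zeros are then counted at each point through the rational Cherednik algebra (§2, §3). The converse implication is proved in §4.

We use the KZ functor of [GGOR] in the deformed form of [R08]. It was compared with cell modules in [CGG], assuming Lusztig's conjectures P1–P15; we do not assume these. Lemma 2.3 is a sum formula in the style of Jantzen. Its proof uses the de Rham complex of [DJO], [DO], which also underlies the Dirac operator of [Ci]. The reduction at $v=\infty$ in 1.4 is close to the leading coefficients of [G02].

We compare our exponents with those of [L21] only in types $A$ and $B$ (6.1). We do not give a uniform proof of the dichotomy [L21, 0.3(a)], which fails for unequal weights (6.2).

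## 1. The discriminant of an ideal

**1.1.** Let $A=\mathbf R[v,v^{-1}]$ and $H_A=A\otimes H$. We recall some facts from [GP, Ch. 8, 9] and [L03, §20].

The algebra $\mathbf R(v)\otimes H$ is split semisimple. The trace $\tau(T_w)=\delta_{w,1}$ equals $\sum_Es_E^{-1}\operatorname{tr}(\cdot,E_v)$, where $s_E\in A$. The lowest power of $v$ in $s_E$ is $v^{-2a_E}$, and this defines $a_E$. We have

(a) $s_{E\otimes\mathrm{sgn}}(v)=s_E(v^{-1})$;

(b) $a_{E\otimes\mathrm{sgn}}-a_E=\omega_E$;

(c) $T_{w_0}^2$ acts on $E_v$ as $v^{2\omega_E}$.

Let $\sigma_E$ be the number of zeros of $s_E$ in $\mathbf C^*$. (Zeros are always counted with multiplicity.) By (a), $\sigma_E=\sigma_{E\otimes\mathrm{sgn}}=2a_E+2a_{E\otimes\mathrm{sgn}}$.

Let $(\,,)$ be the symmetric bilinear form for which the $T_w$ are orthonormal. We have $(x,y)=\tau(xy^\flat)$, where $T_w^\flat=T_{w^{-1}}$. Since $\flat$ fixes each $e_I$, multiplication by $e_I$ is an orthogonal projection.

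For $I\subset\operatorname{Irr}(W)$ we set $H_I=\{x\in H_A;\,e_Ix=x\}$. This is a two-sided ideal, and a direct summand of $H_A$ as an $A$-module. Its discriminants for the forms $(x,y)$ and $\tau(xy)$ agree up to a unit. Let $\ell(I)$ be the number of zeros of this discriminant in $\mathbf C^*$. We set
$$\Omega(I)=\sum_{E\in I}d_E^2\,\omega_E.$$

**Lemma 1.2.** *We have $\ell(I)\ge2\Omega(I)$. If equality holds, then $H_I=A\otimes U$ for a subspace $U$ of $\bigoplus_w\mathbf Rc_w$.*

Let $p$ be a generator of the top exterior power $\Lambda^nH_I\subset\Lambda^nH_A$. Each basis of $H_A$ gives coordinates for $p$. Let $\delta_+$ and $\delta_-$ be the highest and lowest exponents of $v$ in the coordinates for the basis $T_w$. The discriminant is the sum of the squares of these coordinates. Since the coefficients are real, $\ell(I)=2(\delta_+-\delta_-)$.

The transition matrix between the bases $c_w$ and $T_w$ is invertible over $\mathbf Z[v^{-1}]$. Hence the highest exponent in the coordinates for $c_w$ is $\delta_+$. Similarly the transition matrix between $c_w$ and $\bar T_w=T_{w^{-1}}^{-1}$ is invertible over $\mathbf Z[v]$, so these two bases give the same lowest exponent.

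We have $T_{w_0}\bar T_w=T_{w_0w}$. Thus the coordinates of $p$ for $\bar T_w$ are, up to order and sign, those of $T_{w_0}p$ for $T_w$. Since $\det(T_s,E_v)=\pm v^{L(s)\chi_E(s)}$, we have $\det(T_{w_0},E_v)=\pm v^{d_E\omega_E}$. Hence $T_{w_0}p=\pm v^{\Omega(I)}p$.

It follows that the lowest exponent in the coordinates for $c_w$ is $\delta_-+\Omega(I)$. This is at most $\delta_+$, which proves the inequality. If equality holds, then $p$ is a power of $v$ times a constant decomposable vector. The lemma follows.

**1.3.** We say that $I$ is *closed* if $H_I$ is spanned by a subset of the basis $\{c_w\}$. By the definition of $\le_{LR}$, the closed sets are exactly the upper sets for $\le$.

**Lemma 1.4.** (a) *$\omega$ is constant on each family.*

(b) *A closed set is a union of families.*

(c) *If $I$ is a union of families and $\ell(I)=2\Omega(I)$, then $I$ is closed.*

For $i\ne j$, the element $v^{2i}-v^{2j}$ is a unit of $\mathbf Z((v^{-1}))$. Hence the spectral projections of $T_{w_0}^2$ lie in $\mathbf Z((v^{-1}))\otimes H$, and (a) follows from 1.1(c).

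We prove (b). Let $B$ be the matrix whose columns express the $c_w\in H_I$ in the basis $T_y$. Its entries lie in $\mathbf Z[v^{-1}]$, and ${}^tBB\equiv1\bmod v^{-1}$. Hence the orthogonal projection $B({}^tBB)^{-1}\,{}^tB$ has entries in $\mathbf Z[[v^{-1}]]$. It maps $1$ to $e_I$, and (b) follows.

We prove (c). Let $(\pi_{x,y})$ be the matrix of multiplication by $e_I$ in the basis $T_w$. Its entries lie in $\mathbf Z((v^{-1}))$ and satisfy $\pi_{x,x}=\sum_y\pi_{x,y}^2$. Comparing degrees, we see that they lie in $\mathbf Z[[v^{-1}]]$. The same identity then shows that the constant term $\pi^0$ is a diagonal matrix with entries $0$ or $1$.

Let $U$ be as in 1.2. The trace of $\pi^0$ is $\dim U$. Since $c_w\equiv T_w\bmod v^{-1}$, the map $c_w\mapsto T_w$ carries $U$ into the image of $\pi^0$, hence onto it. Thus $U$ is spanned by a subset of the $c_w$. The lemma is proved.

## 2. Standard modules

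**2.1.** We fix $k\in\mathbf C$ with $\operatorname{Re}k>0$. Let $R=\mathbf C[[\varpi]]$, let $K$ be its field of fractions, and let $\kappa=k+\varpi$. Through $v\mapsto\exp(\pi i\kappa)$ we identify $R$ with the completion of $\mathbf C[v,v^{-1}]$ at $\zeta=\exp(\pi ik)$. We set $H_R=R\otimes H$.

The rational Cherednik algebra over $R$ is generated by $W$, $x\in V$ and $y\in V^*$. The $x$ commute with each other, the $y$ commute with each other, $W$ acts on both in the natural way, and
$$[y,x]=\langle y,x\rangle+\kappa\sum_tL_t\langle y,(t-1)x\rangle\,t.$$
Let $\mathcal O$ be its category $\mathcal O$, and let $\mathcal O_k$ be the subcategory of objects killed by $\varpi$.

The standard module $\Delta(E)=R\otimes S(V)\otimes E$ is free over $R\otimes S(V)$. The costandard module $\nabla(E)$ has the same underlying graded space, with $V^*$ acting by partial derivatives. Their reductions modulo $\varpi$ are denoted by $\Delta_k(E)$ and $\nabla_k(E)$. Let $D(E)$ be the simple quotient of $\Delta_k(E)$.

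**2.2.** We use the following results from [GGOR] and [R08, §4, §5].

(a) The space $\operatorname{Hom}(\Delta(E),\nabla(E))$ is generated by a map $\iota$ which is the identity in degree $0$. All other groups $\operatorname{Ext}^i(\Delta(E),\nabla(E'))$ vanish. The category $K\otimes\mathcal O$ is semisimple, and $K\otimes\iota$ is an isomorphism of simple objects.

(b) The projective cover $P(E)$ of $D(E)$ in $\mathcal O$ has a filtration by standard modules. In it, $\Delta(E')$ occurs $[\nabla_k(E'):D(E)]$ times, and $\Delta(E)$ occurs once, at the top.

(c) The category $\mathcal O_k$ has a duality which fixes each $D(E)$ and exchanges $\Delta_k(E)$ and $\nabla_k(E)$.

(d) There is a projective $P\in\mathcal O$ with $\operatorname{End}(P)^{op}=H_R$. The functor $\mathrm{KZ}=\operatorname{Hom}(P,\cdot)$ maps $\Delta(E)$ to a lattice in $K\otimes E_v$. For $M\in\mathcal O_k$, the dimension of $\mathrm{KZ}(M)$ is the rank of $M$ over $S(V)$.

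Since $\Delta_k(E)$ is torsion free over $S(V)$, we deduce from (c) and (d):

(e) *$\mathrm{KZ}$ kills no nonzero subobject of $\Delta_k(E)$ and no nonzero quotient of $\nabla_k(E)$.*

We regard $\Delta(E)$ as a submodule of $\nabla(E)$ through $\iota$. The quotient $J(E)=\nabla(E)/\Delta(E)$ has finite length, and $J(E)/\varpi J(E)=\nabla_k(E)/D(E)$.

**Lemma 2.3.** *In the Grothendieck group of $\mathcal O_k$ we have*
$$[J(E)]=\sum_{E'}\nu_m(E,E')\,[\Delta_k(E')].$$
*The sum is over the $E'$ such that $m=k(\omega_E-\omega_{E'})$ is a positive integer.*

Let $x_i$, $y_i$ be dual bases of $V$, $V^*$. Fix $n>0$ and set $C^p=\Delta(E)_{n-p}\otimes\Lambda^pV$. Let $d=\sum_iy_i\otimes\epsilon_i$ and $\partial=\sum_ix_i\otimes\epsilon_i^*$, where $\epsilon_i$ is exterior multiplication by $x_i$ and $\epsilon_i^*$ is contraction with $y_i$. Both maps commute with $W$.

Let $z=\sum_tL_t\,t$. We have $[\sum_ix_iy_i,x]=x+\kappa[z,x]$. Hence $\sum_ix_iy_i$ acts on $\Delta(E)_j$ as $j+\kappa(z-\omega_E)$. Moreover
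$$d\partial+\partial d=\sum_ix_iy_i+\sum_{i,j}[y_i,x_j]\otimes\epsilon_i\epsilon_j^*.$$
Since $t-1$ has rank one on $V$, its extension to $\Lambda V$ as a derivation is again $t-1$. It follows that $d\partial+\partial d$ acts on the $E'$-isotypic part of $C^\bullet$ as the scalar
$$\lambda=n+\kappa(\omega_{E'}-\omega_E).$$
This scalar has valuation $1$ if $n=k(\omega_E-\omega_{E'})$, and is a unit otherwise.

The Koszul complex $(C^\bullet,\partial)$ is exact. Let $Z^p$ be the kernel of $\partial$ on $C^p$. Then $\partial$ identifies $C^p/Z^p$ with $Z^{p-1}$, and $\partial d=\lambda$ on $Z^{p-1}$. Hence the submodules $Z^p\oplus dZ^{p-1}$ form an acyclic subcomplex of $(C^\bullet,d)$, and the quotient complex has terms $Z^{p-1}/\lambda Z^{p-1}$.

The complex obtained by replacing $\Delta(E)$ with $\nabla(E)$ is a polynomial de Rham complex, so it is exact. Taking Euler characteristics of $W$-modules of finite length, we obtain
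$$\sum_p(-1)^p[J(E)_{n-p}\otimes\Lambda^pV]=\sum_p(-1)^p[Z^p/\lambda Z^p].$$

Since $[C^p]=[Z^p]+[Z^{p-1}]$, we have $\sum_p(-1)^p[Z^p]=\sum_p(-1)^{p-1}p\,[C^p]$. Let $f(q)=\det(1-qw,V)$. As a character of $W$, the last sum is the coefficient of $q^n$ in
$$-\chi_E\,q f'(q)/f(q)=\chi_E\sum_{m\ge1}q^m\operatorname{tr}(w^m,V).$$

Thus $f(q)$ times the graded character of $J(E)$ equals $\sum_{E'}\nu_m(E,E')q^m\chi_{E'}$, summed as in the lemma. The graded character of $\Delta_k(E')$ is $\chi_{E'}/f(q)$. Since graded characters determine classes in the Grothendieck group, the lemma follows.

**2.4.** We write $E\prec E'$ if there is a sequence from $E$ to $E'$ consisting of at least one step, with all steps of type 0.3(ii). This is a strict partial order, and tensoring with $\mathrm{sgn}$ reverses it. From now on an *upper set* means an upper set for $\prec$.

(a) *If $D(E)$ occurs in $J(E')$, then $E\prec E'$. The same holds if $E\ne E'$ and $D(E)$ occurs in $\Delta_k(E')$ or $\nabla_k(E')$.*

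The composition factors of $\Delta_k(E')$ or $\nabla_k(E')$ other than $D(E')$ occur in $J(E')$. By 2.3, any composition factor of $J(E')$ occurs in some $\Delta_k(E'')$ with $E''\prec E'$. Hence (a) follows by induction on $\omega_{E'}$. From (a) and 2.3 we deduce:

(b) *Assume that $m=k(\omega_{E'}-\omega_E)$ is a positive integer and that no $E''$ satisfies $E\prec E''\prec E'$. Then $[J(E'):D(E)]=\nu_m(E,E')$.*

If $[J(E'):D(E)]\ne0$, then $D(E)$ occurs in $J(E')/\varpi J(E')$. Thus (a) and (b) show that $\prec$ is generated by the relations $[\Delta_k(E'):D(E)]\ne0$, for $E\ne E'$ and $k>0$.

**2.5.** By 2.2(a), we have $\operatorname{Hom}(\Delta(E''),\Delta(E'))=0$ for $E''\ne E'$. By 2.2(b) and 2.4(a), the kernel of $P(E)\to\Delta(E)$ is filtered by modules $\Delta(E'')$ with $E\prec E''$. Hence $\operatorname{Ext}^1(\Delta(E),\Delta(E'))=0$ unless $E\prec E'$. We can therefore rearrange a standard filtration of $P$ along any total order refining $\prec$, with the larger elements at the bottom.

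For an upper set $I$, let $P_I$ be the intersection of $P$ with the $I$-isotypic part of $K\otimes P$. We obtain the following.

(a) *$P_I$ is filtered by modules $\Delta(E)$ with $E\in I$, and $P/P_I$ by modules $\Delta(E)$ with $E\notin I$. We have $\mathrm{KZ}(P_I)=R\otimes H_I$.*

(b) *If $I'\subset I$ are upper sets and $\omega$ is constant on $I-I'$, then $P_I/P_{I'}=\bigoplus_{E\in I-I'}\Delta(E)\otimes M_E$, where $M_E$ is a free $R$-module of rank $d_E$.*

## 3. Counting the zeros

**3.1.** We keep the notation of §2. Let $g_E(k)$ be the length of $\mathrm{KZ}(J(E))$. By 2.3,

(a) $g_E(k)=\sum_{E'}\nu_m(E,E')\,d_{E'}$, summed as in 2.3.

We show:

(b) *If $I$ is an upper set, the discriminant of $H_I$ vanishes at $\zeta$ to order*
$$\sum_{E\in I}\bigl(2d_E\,g_E(k)-d_E^2\operatorname{ord}_\zeta s_E\bigr).$$

We argue by induction on $|I|$. Let $E$ be minimal in $I$ and let $I'=I-\{E\}$, so that $P_I/P_{I'}=\Delta(E)\otimes M_E$. Let $N=\mathrm{KZ}(\Delta(E))$ and $N'=\mathrm{KZ}(\nabla(E))$. These are lattices $N\subset N'$ in $K\otimes E_v$.

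By 2.2(a) and 2.5(a), restriction to $P_I$ identifies $N'=\operatorname{Hom}(P,\nabla(E))$ with
$$\operatorname{Hom}(\Delta(E)\otimes M_E,\nabla(E))=M_E^*.$$
Since $P$ is projective, we have a surjection
$$R\otimes H_I=\operatorname{Hom}(P,P_I)\longrightarrow N\otimes M_E=\operatorname{Hom}_R(N',N).$$
An element $x\in H_R$ acts on $f\in N'$ by $f\mapsto f\circ x$. Hence this surjection is the action map, and its kernel is $R\otimes H_{I'}$.

It follows that the discriminant of $R\otimes H_I$ is the product of that of $R\otimes H_{I'}$ and that of $\operatorname{Hom}_R(N',N)$ for the form $s_E^{-1}\operatorname{tr}(xy)$. The lattice $\operatorname{End}_R(N')$ is unimodular for $\operatorname{tr}(xy)$, and it contains $\operatorname{Hom}_R(N',N)$ with colength $d_Eg_E(k)$. This proves (b).

**Proposition 3.2.** *If $I$ is an upper set, then $\ell(I)=2\Omega(I)$.*

We set
$$\alpha_E=\frac1{d_E}\sum_{E'}(\omega_E-\omega_{E'})_+\,\bar\nu(E,E')\,d_{E'}.$$
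We sum 3.1(b) over all $k$ with $0<\operatorname{Re}k\le2|W|$. Each $\zeta\in\mathbf C^*$ then occurs $|W|$ times.

For a pair with $\omega_{E'}<\omega_E$, the integer $m$ in 3.1(a) runs from $1$ to $2|W|(\omega_E-\omega_{E'})$. The average of $\operatorname{tr}(w^m,V)$ over this range is $\dim V^w$. Hence $\sum_kg_E(k)=2|W|\,d_E\alpha_E$, and

(a) $\ell(I)=\sum_{E\in I}d_E^2\,(4\alpha_E-\sigma_E)$.

The class function $\sum_{E'}\bar\nu(E,E')\chi_{E'}$ is $w\mapsto\chi_E(w)\dim V^w$. Evaluating it at $1$ and at the reflections gives
$$\sum_{E'}\bar\nu(E,E')\,d_{E'}=r\,d_E,\qquad\sum_{E'}\bar\nu(E,E')\,d_{E'}\,\omega_{E'}=(r-1)\,d_E\,\omega_E.$$
Tensoring with $\mathrm{sgn}$ preserves $\bar\nu$ and changes the sign of $\omega$. We deduce that

(b) $\alpha_E-\alpha_{E\otimes\mathrm{sgn}}=\omega_E$.

Let $\eta_E=2\alpha_E+2\alpha_{E\otimes\mathrm{sgn}}-\sigma_E$, and let $\eta(I)=\sum_{E\in I}d_E^2\eta_E$. By (a), (b) and 1.2, every upper set $I$ satisfies
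$$\eta(I)=\ell(I)-2\Omega(I)\ge0.$$

Let $I^c$ be the complement of an upper set $I$. Then $I^c\otimes\mathrm{sgn}$ is an upper set, and $\eta_{E\otimes\mathrm{sgn}}=\eta_E$. Hence $\eta(I^c)\ge0$ as well. For the whole of $\operatorname{Irr}(W)$ we have $\ell=\Omega=0$, so $\eta(I)+\eta(I^c)=0$. Thus $\eta(I)=0$, and the proposition is proved.

**3.3.** Applying 3.2 to two upper sets which differ by $E$ alone, we find that $\eta_E=0$. This says that $\alpha_E+\alpha_{E\otimes\mathrm{sgn}}=a_E+a_{E\otimes\mathrm{sgn}}$. Together with 3.2(b) and 1.1(b), it gives $a_E=\alpha_{E\otimes\mathrm{sgn}}$. Theorem 0.6 is proved.

**3.4.** Let $\preceq$ be the preorder generated by 0.3(i) and 0.3(ii). By 1.4(a), its equivalence classes are the families. A set which is upward stable for $\preceq$ is both an upper set and a union of families. It is therefore closed, by 3.2 and 1.4(c). Hence

(a) $E\le E'$ *implies* $E\preceq E'$.

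Together with 1.4(b), this shows that the equivalence classes for $\le$ are the families. It remains to prove the converse of (a).

## 4. Adjacent families

**4.1.** Let $F,F'$ be families such that $F'$ covers $F$ for $\preceq$. Let $h=\omega_{F'}-\omega_F$. Let $I$ be the union of the families strictly above $F$ for $\preceq$, other than $F'$. Then $I$, $I\cup F'$ and $I\cup F\cup F'$ are upward stable for $\preceq$.

Fix $m\ge1$ and take $k=m/h$ in 2.1. We set
$$Y=R\otimes(H_{I\cup F\cup F'}/H_I),\qquad Y'=R\otimes(H_{I\cup F'}/H_I),\qquad Y''=Y/Y'.$$
The isotypic projection $K\otimes Y\to K\otimes Y'$ induces an $H_R$-linear map
$$\gamma:Y''\to(K\otimes Y')/Y'.$$
By 2.5, we have isotypic decompositions $Y''=\bigoplus_{E\in F}Y''_E$ and $Y'=\bigoplus_{E'\in F'}Y'_{E'}$.

Fix $E\in F$ and $E'\in F'$, and let $\gamma_{E,E'}$ be the corresponding component of $\gamma$. Let $\Gamma_\zeta(E,E')$ be the bimodule generated by $\gamma_{E,E'}$ over $\operatorname{End}_{H_R}(Y'_{E'})$ and $\operatorname{End}_{H_R}(Y''_E)$. Its definition involves only $H$ and the point $\zeta=\exp(\pi im/h)$.

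**Proposition 4.2.** *The $R$-module $\Gamma_\zeta(E,E')$ has length $d_Ed_{E'}\,\nu_m(E,E')$.*

Let $J=J(E')$ and $\mathcal E=\operatorname{Hom}(\Delta(E),J)$. No $E''$ satisfies $E\prec E''\prec E'$. Hence $J$ has no composition factor $D(E'')$ with $E\prec E''$, and so $\mathcal E=\operatorname{Hom}(P(E),J)$. By 2.4(b),

(a) *$\mathcal E$ has length $\nu_m(E,E')$.*

Moreover $\dim\mathcal E/\varpi\mathcal E=[J/\varpi J:D(E)]$. The same argument applies to the dual of $J/\varpi J$, and shows that

(b) $\dim\operatorname{Hom}(J,\nabla_k(E))=\dim\mathcal E/\varpi\mathcal E$.

Let $P_1=P_{I\cup F\cup F'}$ and $X=P_1/P_I$, so that $Y=\mathrm{KZ}(X)$. By 2.5(b) there is an exact sequence
$$0\to\bigoplus_{E_1\in F'}\Delta(E_1)\otimes M_{E_1}\to X\to\bigoplus_{E_1\in F}\Delta(E_1)\otimes M_{E_1}\to0.$$
By 2.2(a), restriction identifies $\operatorname{Hom}(X,\nabla(E'))$ with $M_{E'}^*$. Let $f_\phi$ be the map corresponding to $\phi\in M_{E'}^*$. After tensoring with $K$, it is the projection onto the $E'$-isotypic part followed by $\phi$.

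The composite of $f_\phi$ with $\nabla(E')\to J$ factors through the right-hand term of the sequence. Its restriction to $\Delta(E)\otimes\mu$, for $\mu\in M_E$, is an element $\xi(\mu,\phi)$ of $\mathcal E$. We show:

(c) *The elements $\xi(\mu,\phi)$ generate $\mathcal E$.*

Assume that they do not. By Nakayama's lemma, their images span a proper subspace of $\mathcal E/\varpi\mathcal E$. Composition gives a pairing
$$\operatorname{Hom}(J,\nabla_k(E))\times\mathcal E/\varpi\mathcal E\to\operatorname{Hom}(\Delta(E),\nabla_k(E))=\mathbf C.$$
By (b), there is a nonzero $u:J\to\nabla_k(E)$ such that $u\circ\xi(\mu,\phi)=0$ for all $\mu,\phi$. We regard $u$ as a map from $\nabla(E')$ to $\nabla_k(E)$.

Let $f:P\to\nabla(E')$ be any map. It vanishes on $P_I$, and it induces some $f_\phi$ on $X$. The map $uf_\phi$ factors through the right-hand term of the sequence. It vanishes on $\Delta(E)\otimes M_E$ by the choice of $u$, and on the other summands by 2.2(a). Thus $uf$ vanishes on $P_1$. Since $\operatorname{Hom}(P/P_1,\nabla_k(E))=0$, we have $uf=0$.

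Hence $\mathrm{KZ}(u)=0$. The image of $u$ is then a nonzero quotient of $\nabla_k(E')$ killed by $\mathrm{KZ}$. This contradicts 2.2(e) and proves (c).

We have $J\subset(K\otimes\Delta(E'))/\Delta(E')$. Any nonzero subobject of $J$ therefore contains a nonzero subobject of $\Delta_k(E')$. By 2.2(e), $\mathrm{KZ}$ is injective on $\mathcal E$.

Finally, $Y''_E=\mathrm{KZ}(\Delta(E))\otimes M_E$ has endomorphism ring $\operatorname{End}_R(M_E)$, and similarly for $Y'_{E'}$. The map $\mathrm{KZ}(\xi(\mu,\phi))$ is the contraction of $\gamma_{E,E'}$ with $\mu$ and $\phi$. By (c), $\Gamma_\zeta(E,E')$ is isomorphic to $\mathcal E\otimes\operatorname{Hom}_R(M_E,M_{E'})$. The proposition now follows from (a).

**4.3.** We prove the converse of 3.4(a). It is enough to show that $F\le F'$ in the setting of 4.1.

Assume that this fails. By 3.4(a), the set $I\cup F$ is then upward stable for $\le$, so it is closed. The set $I\cup F'$ is closed by 3.4. The ideals $H_{I\cup F}$ and $H_{I\cup F'}$ are thus spanned by subsets of the basis $\{c_w\}$. Their sum is therefore a direct summand of $H_A$, and so
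$$H_{I\cup F\cup F'}=H_{I\cup F}+H_{I\cup F'}.$$

It follows that $\gamma=0$ for every $m$. By 4.2, no element of $F$ is linked to an element of $F'$. But $F'$ covers $F$ for $\preceq$, so they must be joined by a single step of type 0.3(ii). This is a contradiction. Theorem 0.3 is proved.

**4.4.** By 0.3, Proposition 4.2 applies to any pair of adjacent families. It gives 0.5(a) for $m\ge1$.

The automorphism $\theta$ preserves each family, hence the ideals in 4.1. It carries $\Gamma_{-\zeta}(E,E')$ to $\Gamma_\zeta(E^\theta,E'^\theta)$. Since replacing $m$ by $m+h$ replaces $\zeta$ by $-\zeta$, this gives 0.5(b) for $m\ge1$. Both statements extend to all $m$, because $\nu_{m+|W|}=\nu_m$. Theorem 0.5 is proved.

## 5. Type B

**5.1.** Let $W$ be of type $B_n$. Let $a$ be the weight of the transpositions and $b$ the weight of the sign changes. We index $\operatorname{Irr}(W)$ by bipartitions $(\lambda,\mu)$ of $n$, with $((n),\emptyset)$ the unit representation. Then
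$$\omega_{(\lambda,\mu)}=b(|\lambda|-|\mu|)+2a\cdot(\text{sum of the contents of all boxes}).$$

Fix a large integer $N$. The *symbol* of $(\lambda,\mu)$ has the two rows $\lambda_i+N-i+b/a$ and $\mu_i+N-i$, for $1\le i\le N$. Up to a constant, $\omega$ is $a$ times the sum of the squares of the entries. Two bipartitions are in the same family if and only if their symbols have the same multiset of entries ([BK], [Ch]).

A *hook move* removes a rim hook of some length $d$ from $\lambda$ or $\mu$, and then adds a rim hook of length $d$ to either component. It replaces two entries $\beta,\beta'$ of the symbol by $\beta-d,\beta'+d$, each in its own row.

**Corollary 5.2.** *We have $(\lambda,\mu)\le(\lambda',\mu')$ if and only if $(\lambda',\mu')$ can be reached from $(\lambda,\mu)$ by hook moves, none of which decreases $\omega$.*

The trace of $w^m$ on $V$ is the sum of the numbers $d\varepsilon^{m/d}$ over the cycles of $w$ whose length $d$ divides $m$, where $\varepsilon$ is the sign of the cycle. Under the characteristic map [Mac, I, App. B], multiplication by this class function becomes the operator

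(a) $\displaystyle\sum_{d\mid m}\ \sum_{i\in\mathbf Z/2}p_d^{(i+m/d)}\,(p_d^{(i)})^\perp$.

Here $p_d^{(i)}$ is the power sum in the $i$-th set of variables. By the Murnaghan–Nakayama rule, two distinct linked bipartitions differ by a hook move.

Conversely, suppose that two distinct bipartitions differ by a hook move. If the hook passes from one component to the other, then $d$ is determined and $\nu_d=\pm1$. Otherwise two entries of one row are replaced by two others. There are then two possible lengths $d$, each arising in exactly one way, and for the smaller one (a) gives $\nu_{2d}=\pm1$. Thus the two bipartitions are linked.

A hook move changes $\omega$ by $2ad(\beta'-\beta+d)$. This is zero exactly when the move preserves the multiset of entries. Such moves exchange two entries between the rows, and they connect each family. The corollary now follows from 0.3.

**5.3.** A hook move which increases $\omega$ pulls two entries apart. Hence $\le$ implies the dominance order on the multisets of entries.

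When $a$ divides $b$, the dominance order coincides with Geck's inductively defined preorder, by [GJ]. In that case we obtain that $\le$ implies Geck's preorder, as conjectured in [G12], [GI13]. We do not carry out this comparison for other weights.

## 6. Examples

**6.1. Equal weights.** In type $A$ the analogue of 5.2(a) is $\sum_{d\mid m}p_dp_d^\perp$. Adjacent partitions differ by the position of one box, and the two possible hook lengths are $1$ and $h$. Hence $\nu_m=1$ for $0<m<h$, and the exponents are those of $A_{h-1}$.

In type $B$, by [L21, 2.4], one of two dual edges between special representations moves a single box from one component to the other. By 5.2(a), $\nu_m$ is then $1$ for odd $m$ and $0$ for even $m$. The exponents are those of $B_{h/2}$.

An edge and its dual have the same numbers $\nu_m$. In both types we recover the exponents of the larger of the two groups $W'$ of [L21, 0.4].

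**6.2. Type $B_5$ with $a=2$, $b=1$.** Doubling the entries of a symbol gives the beta-numbers of a partition of $10$ with empty $2$-core. By 5.3, $\le$ implies dominance of these partitions.

The bipartitions $E=((1),(2,2))$ and $E'=((2,2),(1))$ differ by a hook move. They give the partitions $(3,3,3,1)$ and $(4,3,3)$. The only partition strictly between these is the $2$-core $(4,3,2,1)$. Hence $E<E'$ are adjacent, with $h=6$. We have $E'=((2,2),(1))=E\otimes\mathrm{sgn}$, so 1.1(b) gives
$$a_E-a_{E'}=a_{E'\otimes\mathrm{sgn}}-a_{E\otimes\mathrm{sgn}}=3.$$
Thus [L21, 0.3(a)] does not extend to unequal weights.

The bipartitions $((2,2,1),\emptyset)$ and $(\emptyset,(3,2))$ give the partitions $(4,3,1,1,1)$ and $(5,2,2,1)$, which are comparable for dominance. The only partitions strictly between them are $(4,3,2,1)$ and $(5,2,1,1,1)$, and both have nonempty $2$-core. The two bipartitions do not differ by a hook move, so they are incomparable for $\le$. Thus $\le$ can be strictly weaker than dominance. A similar phenomenon for Geck's preorder is noted in [GI13].
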